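\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Eigenfunctions weakly contained in a Bernoulli action are Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group $G$ with symmetric space $X$. We show that a $\Gamma$-invariant random joint eigenfunction of finite energy on $X$ is weakly contained in every free action of $\Gamma$ if and only if it is a Maass form plus a multiple of a tempered Gaussian wave. The same holds on the buildings of split $p$-adic groups.

For Lie groups of rank one we prove more: for any action weakly contained in a Bernoulli action, the whole singular part of the induced Koopman representation is Gaussian. This fails for every nonzero subrepresentation of $L^2(G)$.
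\end{abstract}

\section{Introduction}

Let a countably infinite group $\Gamma$ act on a standard probability space $Y$, preserving the measure. A measurable function $F$ on $Y$ with finitely many values gives an invariant process $(F(\gamma^{-1}y))_{\gamma\in\Gamma}$. The action is \emph{weakly contained} in another one if each of these processes is a weak* limit of processes coming from the other action. The notion is due to Kechris \cite{kechris}; for this form of it see \cite[Lemma 8]{aw}.

We call an action \emph{local} if it is weakly contained in the Bernoulli action on $[0,1]^\Gamma$. Its processes can then be approximated by applying rules of bounded radius to i.i.d.\ labels. By the theorem of Ab\'ert and Weiss \cite{aw}, the local actions are exactly those that are weakly contained in every free action. The free ones among them form the least weak equivalence class of free actions, and one would like to know what the members of this class look like. For an amenable group every action is local. We will see that for lattices in simple groups, locality is so restrictive that the spectrum of a function can determine its distribution.

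Throughout, $G$ is either a connected noncompact simple Lie group with finite center (the \emph{real case}), or the group of points of a split, simply connected, almost simple group over a $p$-adic field (the \emph{$p$-adic case}). Let $K$ be a maximal compact subgroup, the group of integral points in the $p$-adic case. Let $X=G/K$ and let $\Gamma$ be a lattice in $G$.

By an \emph{eigenfunction} we mean a joint eigenfunction of the invariant differential operators on $X$, or of the Hecke operators in the $p$-adic case. Equivalently, it is a continuous function $f$ on $X$ with
\[
\int_K f(gkh)\,dk=\varphi(h)f(g)\qquad(g,h\in G)
\]
for a spherical function $\varphi$. On a symmetric space of rank one these are just the eigenfunctions of the Laplacian. We say that $\varphi$ is \emph{tempered} if it is a diagonal matrix coefficient of a unitary representation weakly contained in $L^2(G)$. If $\varphi$ is real and tempered, its \emph{Gaussian wave} is the centered Gaussian field on $X$ with covariance $\varphi(g^{-1}h)$.

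A random eigenfunction $f$ with $\Gamma$-invariant law has \emph{finite energy} if $\int_{\Gamma\backslash X}\E f^2<\infty$. It is \emph{local} if the action of $\Gamma$ on its law is local. Our first theorem classifies these.

\begin{theorem}\label{waves}
Let $f$ be a real $\Gamma$-invariant random eigenfunction of finite energy, with spherical function $\varphi$, and assume that $f$ is not deterministic. Then $f$ is local if and only if $\varphi$ is tempered and $f-\E f$ is a constant multiple of the Gaussian wave of $\varphi$.
\end{theorem}

The mean $\E f$ is a square integrable eigenfunction on $\Gamma\backslash X$, that is, a Maass form. Note that the law of $f-\E f$ is only assumed to be $\Gamma$-invariant, and turns out to be $G$-invariant. A Poisson process on $G$ is a Bernoulli action of $\Gamma$, so the theorem covers weak limits of Poisson factors. The analogous statement for $\mathbb{Z}^d<\mathbb{R}^d$ is false, as a plane wave with a random phase shows.

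The closest earlier result is on regular trees. There, Harangi and Vir\'ag \cite{hv} showed that tempered Gaussian waves are limits of factors of i.i.d. Backhausz and Szegedy \cite{bs} proved the converse, answering a question of Vir\'ag, as a consequence of their theorem on almost eigenvectors of random regular graphs. Dembo and McKenzie \cite{dm} extended their work to graphs of finite cone type. The proof in \cite{bs} rests on entropy inequalities obtained by counting in random finite graphs. We use neither entropy nor finite models, and so we can treat lattices of any dimension and rank.

On symmetric spaces, Gaussian waves were studied by Ab\'ert, Bergeron and Le Masson \cite{abm}, who proposed a form of Berry's random wave conjecture for Benjamini--Schramm convergent sequences. Theorem \ref{waves} does not concern the eigenfunctions of any given manifold. It says that the Gaussian wave is the only universal one: up to scaling, no other centered random eigenfunction of finite energy can be simulated in all free actions.

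Theorem \ref{waves} is a special case of a statement on Koopman representations. For an action on $Y$, let $\widehat{Y}=\Gamma\backslash(Y\times G)$ be the induced probability space, on which $G$ acts from the right. Let $L^2_*(Y)\subseteq L^2(\widehat{Y})$ consist of the functions $h$ with $\int_Y h(y,g)\,dy=0$ for almost every $g$. This is the representation of $G$ induced from $L^2_0(Y)$. A subrepresentation $\cV\subseteq L^2_*(Y)$, closed under complex conjugation, is \emph{Gaussian} if for every real $h\in\cV$ and almost every $g\in G$, the random variable $h(\cdot,g)$ has the normal law $\mathcal{N}(0,\|h\|^2)$. The \emph{singular part} of a representation is its largest subrepresentation that has no nonzero intertwiner into $L^2(G)$.

\begin{theorem}\label{singular}
Let $Y$ be a local action of $\Gamma$.\newline
1) The closed span of all irreducible subrepresentations of $L^2_*(Y)$ that have a nonzero $K$-fixed vector is Gaussian.\newline
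2) If $G$ is a Lie group of real rank one, then the singular part of $L^2_*(Y)$ is Gaussian.
\end{theorem}

By 1), eigenfunctions of finite energy that live on the same local action and have different spherical functions are independent. Part 2) includes singular continuous spectrum and all $K$-types. For instance, it applies to eigenforms of the Hodge Laplacian on odd dimensional hyperbolic spaces, since there the Casimir operator has no eigenvalue in $L^2(G)$. One may compare it with the theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{fs}, by which an ergodic stationary sequence with continuous spectral measure on a symmetrized Kronecker set is Gaussian.

Part 2) is sharp. Let $\varepsilon_\gamma$ ($\gamma\in\Gamma$) be independent uniform signs. The map
\[
w\longmapsto \sum_{\gamma\in\Gamma}\varepsilon_\gamma\, w(\gamma^{-1}g)
\]
embeds $L^2(G)$ in $L^2_*(\{\pm1\}^\Gamma)$. For real $w\neq0$ the image is not Gaussian, as its fourth cumulant is $-2\sum_\gamma w(\gamma^{-1}g)^4$.

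These results fall short of describing all local actions. They say nothing about the absolutely continuous spectrum, and in higher rank we do not know whether 1) extends to every irreducible representation that is not square integrable.

Here is the plan of the proof. In Section \ref{martingale} we reveal the i.i.d.\ labels in a random order, which turns a factor of i.i.d.\ into a martingale whose increments lie in $L^2(G)$. (Factors of i.i.d.\ were compared with finitely supported configurations, for other purposes, in \cite{chv} and \cite{fraczyk}.) The quadratic variation, lifted to the boundary of $X$, gives measures that in the limit are invariant under a horospherical subgroup. Section \ref{horo} contains a rigidity lemma for such measures. In Section \ref{criterion} we combine it with the martingale central limit theorem to get a criterion for Gaussianity. Section \ref{reps} verifies the criterion and proves Theorems \ref{waves} and \ref{singular}.

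\section{Block fields and their increments}\label{martingale}

This section reduces everything to finite martingales.

Normalize the Haar measure so that a Borel fundamental domain $D$ for $\Gamma\backslash G$ has volume $1$. Functions on $\widehat{Y}$ are identified with $\Gamma$-invariant functions on $Y\times G$. On any right $G$-space we write
\[
R_gF(z)=F(zg),\qquad R(\beta)=\int_G\beta(g)R_g\,dg .
\]
A \emph{test function} is a smooth function on $G$ with compact support. In the $p$-adic case smooth means locally constant.

Let $\Omega=([0,1]^2)^\Gamma$ with the product measure and the shift action. We write $\omega_v=(\xi_v,\tau_v)$, and call $\xi_v$ the \emph{label} and $\tau_v$ the \emph{time} of $v\in\Gamma$. A \emph{block field} is a bounded $\Gamma$-invariant Borel function $f$ on $\Omega\times G$ with two properties: $\E f(\cdot,g)=0$ for every $g$, and for every compact $C\subseteq G$ the restriction of $f$ to $\Omega\times C$ depends on $\omega$ only through finitely many labels. The operators $R_g$ and $R(\beta)$, for test functions $\beta$, preserve block fields.

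\begin{lemma}\label{approx}
Let $Y$ be a local action and let $f\in L^2_*(Y)$ be real. Then there are real block fields $f_n$ such that\newline
1) $\langle R_gf_n,f_n\rangle\to\langle R_gf,f\rangle$ for all $g\in G$;\newline
2) the functions $f_n^2$ are uniformly integrable on $\widehat{\Omega}$;\newline
3) $R(\beta)f_n(\cdot,g)\to R(\beta)f(\cdot,g)$ in law, for all test functions $\beta$ and all $g\in G$.
\end{lemma}

\noindent\textbf{Proof.} The function $f$ corresponds to a centered map $F:Y\to L^2(D)$ by the rule $f(y,\gamma x)=F(\gamma^{-1}y)(x)$, $x\in D$. Approximate $F$ in $L^2$ by maps with finitely many values, each value being a bounded function with relatively compact support. By locality, the process of such a map is a weak* limit of processes of maps on $\Omega$ that take the same values and depend on finitely many labels. Pass to a diagonal sequence and subtract the means, which tend to $0$. We get maps $F_n:\Omega\to L^2(D)$ that correspond to block fields $f_n$. Their processes converge in law in $L^2(D)^\Gamma$ to the process of $F$, and $\E\|F_n\|^2\to\E\|F\|^2$.

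By Skorokhod's theorem we can realize all these processes on one probability space $\Lambda$ so that they converge almost surely. Since the norms converge, $f_n\to f$ in $L^2(\Lambda\times\gamma D)$ for every $\gamma$. This gives 2).

It also shows that the $\Gamma$-periodic functions $\E f_n(\cdot,x)^2$ converge to $\E f(\cdot,x)^2$ in $L^1(\Gamma\backslash G)$. Let $C\subseteq G$ be a Borel set that maps to $\Gamma\backslash G$ with bounded multiplicity. On $\Lambda\times C$ we then have $f_n\to f$ in measure, with convergence of the $L^2$ norms, and hence $f_n\to f$ in $L^2(\Lambda\times C)$. Taking $C=Dg$ gives 1), and taking $C$ compact gives 3). $\square$\bigskip

Let $f$ be a block field and $v\in\Gamma$. Let $f_v$ be obtained from $f$ by integrating out the labels $\xi_u$ with $\tau_u>\tau_v$, and let $f_v^-$ be obtained by integrating out $\xi_v$ as well. Put
\[
d_vf=f_v-f_v^-,\qquad Jf=d_ef .
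\]
For a fixed $g$, only finitely many of the $d_vf(\cdot,g)$ are nonzero. Listed in the order of their times, they form a martingale difference sequence with sum $f(\cdot,g)$; here the filtration starts with the $\sigma$-algebra of all the times. The map $J$ commutes with the $R_g$, and
\begin{equation}\label{equiv}
d_vf(\omega,g)=Jf(v^{-1}\omega,v^{-1}g).
\end{equation}

For $w\in L^2(\Omega\times G)$ define a function on $\widehat{\Omega}$ by
\[
Q(w)(\omega,g)=\sum_{\gamma\in\Gamma}|w(\gamma\omega,\gamma g)|^2 .
\]
For every bounded Borel function $F$ on $\widehat{\Omega}$ we have
\begin{equation}\label{unfold}
\int_{\widehat{\Omega}}F\,Q(w)=\int_{\Omega\times G}F\,|w|^2 ,
\end{equation}
and by the Cauchy--Schwarz inequality
\begin{equation}\label{lip}
\|Q(w)-Q(w')\|_1\le\|w-w'\|\,(\|w\|+\|w'\|).
\end{equation}
By (\ref{equiv}), $Q(Jf)=\sum_v|d_vf|^2$ is the quadratic variation of our martingale.

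\begin{lemma}\label{iso}
The map $J$ is an isometry from the block fields into $L^2(\Omega\times G)$. If $f_n$ is as in Lemma \ref{approx}, then the functions $Q(Jf_n)$ are uniformly integrable on $\widehat{\Omega}$.
\end{lemma}

\noindent\textbf{Proof.} Martingale differences are orthogonal, so $\E Q(Jf)(\cdot,g)=\E|f(\cdot,g)|^2$. Integrating over $D$ and using (\ref{unfold}) gives $\|Jf\|=\|f\|$.

Let $\varepsilon>0$. By truncating and recentering, we can write $f_n=f_n'+f_n''$, where the block fields $f_n'$ are uniformly bounded and $\|f_n''\|<\varepsilon$. Burkholder's inequality \cite[Theorem 2.10]{hh} gives
\[
\E\, Q(Jf_n')(\cdot,g)^2\le C\,\E f_n'(\cdot,g)^4
\]
with an absolute constant $C$. Now $Q(Jf_n)\le2Q(Jf_n')+2Q(Jf_n'')$. The first term is bounded in $L^2$, and the second has integral less than $2\varepsilon^2$. $\square$\bigskip

In particular, the matrix coefficient of a real vector in $L^2_*(Y)$ is a limit of matrix coefficients of $L^2(\Omega\times G)$. So \emph{$L^2_*(Y)$ is tempered for every local action $Y$}.

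\section{Horospherical measures}\label{horo}

We now prove the rigidity statement that will make the quadratic variation deterministic.

Let $P=MN$ be a minimal parabolic subgroup, with Levi factor $M$ and unipotent radical $N$, and let $\overline{P}=M\overline{N}$ be its opposite. In the $p$-adic case we take the standard Borel subgroup and split torus. Then $G=PK$ and $dg=dp\,dk$, where $dp$ is a left Haar measure and $dk$ has mass $1$. Fix a central element $a$ of $M$ that contracts $N$, that is, $a^mna^{-m}\to e$ for all $n\in N$. Then $a^{-1}$ contracts $\overline{N}$. In the real case we have the Iwasawa decomposition $G=NAK$, and we take $a\in A$.

Let $G$ act continuously from the right on a compact metrizable space $W$, preserving a probability measure $\zeta$. We say that $W$ \emph{mixes summably} if
\begin{equation}\label{mix}
\sum_{m\ge0}\|R(\beta)R_{a^m}R(\beta')F\|_{L^2(\zeta)}<\infty
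\end{equation}
for all test functions $\beta,\beta'$ and all $F\in C(W)$ with $\zeta(F)=0$. The next lemma is the thickening argument of Margulis \cite{margulis}.

\begin{lemma}\label{generic}
If $W$ mixes summably, then there is a $G$-invariant Borel set $W_0\subseteq W$ with $\zeta(W_0)=1$ such that
\[
\lim_{m\to\infty}\int_N\psi(n)F(zna^m)\,dn=\zeta(F)
\]
for all $z\in W_0$, all $F\in C(W)$ and all probability densities $\psi\in C_c(N)$.
\end{lemma}

\noindent\textbf{Proof.} Let $W_0$ be the set of those $z$ for which
\[
\int_G\beta(g)F(zga^m)\,dg\longrightarrow\zeta(F)\int_G\beta
\]
for all $\beta\in L^1(G)$ and $F\in C(W)$. This set is $G$-invariant. It is enough to test countably many pairs $(\beta,F)$, in which $\beta$ is a test function and $F$ has the form $R(\beta')F'$. So $W_0$ is Borel, and it is conull by (\ref{mix}).

The product map $N\times\overline{P}\to G$ is an open embedding, and it takes the product of $dn$ and a right Haar measure to $dg$. Put $\beta(n\overline{p})=\psi(n)\theta(\overline{p})$, where $\theta$ is a probability density supported in a small neighborhood $U$ of $e$ in $\overline{P}$. We have
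\[
F(zn\overline{p}a^m)=F(zna^m\cdot a^{-m}\overline{p}a^m).
\]
As $U$ shrinks, the sets $a^{-m}Ua^m$ shrink to $e$ uniformly in $m\ge0$. The lemma follows from the uniform continuity of $F$. $\square$\bigskip

A \emph{covariant representation} is a unitary representation $\sigma$ of $P$ on a Hilbert space $\cH$, together with a unital $*$-representation of $C(W)$ on $\cH$, such that
\[
\sigma(p)F\sigma(p)^{-1}=R_pF .
\]
The representation of $C(W)$ extends to bounded Borel functions, with the same relation. A vector $u\in\cH$ defines a measure $\nu_u$ on $W$ by $\nu_u(F)=\langle Fu,u\rangle$.

\begin{lemma}\label{rigid}
Assume that $W$ mixes summably. Let $u$ be an $N$-fixed vector in a covariant representation, with $\nu_u(W\setminus W_0)=0$. If the spectral measure of $u$ for the unitary operator $\sigma(a)$ is singular, then $\nu_u=\|u\|^2\zeta$.
\end{lemma}

\noindent\textbf{Proof.} We may assume $u\neq0$. The finite measure
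\[
\nu=\sum_{m\in\mathbb{Z}}2^{-|m|}\nu_{\sigma(a^m)u}
\]
is $N$-invariant, quasi-invariant under $a$ and concentrated on $W_0$. Let $\Pi$ be the conditional expectation, with respect to $\nu$, on the $N$-invariant sets. The element $a$ normalizes $N$, so it permutes the $N$-invariant sets. It also takes $\nu$ to an equivalent $N$-invariant measure, whose density is therefore $N$-invariant. Multiplying a measure by a positive $N$-invariant density does not change $\Pi$. Hence $\Pi R_a=R_a\Pi$ on bounded functions. Also, $\Pi R_n=\Pi$ for $n\in N$.

Let $F\in C(W)$ with $\zeta(F)=0$, and let $H$ be a Borel version of $\Pi F$. Fix a probability density $\psi\in C_c(N)$ and put $F_m(z)=\int_N\psi(n)F(zna^m)\,dn$. Then
\[
R_{a^m}H=\Pi R_{a^m}F=\Pi F_m .
\]
The $F_m$ are uniformly bounded, and they tend to $0$ on $W_0$ by Lemma \ref{generic}. By dominated convergence for conditional expectations,
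\begin{equation}\label{escape}
H(za^m)\to0\quad\text{for $\nu$-almost every }z .
\end{equation}

For $\varepsilon>0$ let
\[
B=\{z\in W\mid |H(z)|>\varepsilon\text{ and }|H(za^m)|\le\varepsilon\text{ for all }m\ge1\}.
\]
The sets $Ba^m$ ($m\in\mathbb{Z}$) are disjoint. By (\ref{escape}), their union $U$ contains $\{|H|>\varepsilon\}$ up to a $\nu$-nullset. The projection $1_U$ commutes with $\sigma(a)$. Its range is $\bigoplus_m1_{Ba^m}\cH$, on which $\sigma(a)$ is a bilateral shift. So the spectral measure of $1_Uu$ is both singular and absolutely continuous, and $1_Uu=0$.

Since $\varepsilon$ was arbitrary, $H=0$ almost everywhere for $\nu_u$. The density of $\nu_u$ with respect to $\nu$ is $N$-invariant, so $\nu_u(F)=\nu_u(H)=0$. This holds whenever $\zeta(F)=0$, so $\nu_u$ is a multiple of $\zeta$. $\square$\bigskip

Summable mixing will come from the following known estimate. For any test functions $\beta,\beta'$ there are $C,c>0$ such that
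\begin{equation}\label{decay}
\|R(\beta)R_{a^m}R(\beta')\|_{L^2_0(\widehat{\Omega})}\le Ce^{-cm}\qquad(m\ge0).
\end{equation}
Indeed, $L^2_0(\widehat{\Omega})$ is the sum of $L^2_0(\Gamma\backslash G)$ and a subrepresentation of a multiple of $L^2(G)$. On $L^2(G)$, the compression of a translation by $g$ to the $K$-fixed vectors has norm $\Xi(g)$, where $\Xi$ is the Harish-Chandra function \cite{chh}. Dominating $|\beta|$ and $|\beta'|$ by bi-$K$-invariant functions, we get the bound $C\,\Xi(a^m)$, which decays exponentially.

In the real case, $L^2_0(\Gamma\backslash G)$ has no almost invariant vectors \cite{bekka}. In such a representation, the matrix coefficients of smooth vectors decay exponentially, with constants given by Sobolev norms \cite[Section 2.4]{km}. In the $p$-adic case $\Gamma$ is cocompact. Let $e_U$ be the average over a small compact open subgroup $U$ with an Iwahori factorization. On $L^2_0(\Gamma\backslash G)$, the operators $e_UR_{a^m}e_U=(e_UR_ae_U)^m$ are the powers of an operator of finite rank. They tend to $0$ by the Howe--Moore theorem \cite{hm}, and hence do so exponentially.

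\section{A criterion for Gaussianity}\label{criterion}

Let $\delta(p)$ be the modulus of the adjoint action of $p\in P$ on the Lie algebra of $N$. For a unitary representation $\sigma$ of $P$ on $\cH$, the induced representation $\Ind_P^G\sigma$ consists of the maps $\phi:G\to\cH$ with
\[
\phi(pg)=\delta(p)^{1/2}\sigma(p)\phi(g),\qquad\int_K\|\phi(k)\|^2dk<\infty ,
\]
and $G$ acts by right translations. We call $\sigma$ \emph{dispersive} if $\sigma(a)$ has absolutely continuous spectrum on the space of $N$-fixed vectors. This space is allowed to be zero.

\begin{theorem}\label{crit}
Let $Y$ be a local action and let $\cV\subseteq L^2_*(Y)$ be a subrepresentation closed under complex conjugation. Assume that $\cV$ has no nonzero intertwiner into $\Ind_P^G\sigma$ for any dispersive $\sigma$. Then $\cV$ is Gaussian.
\end{theorem}

For the rest of the section, fix a real $f\in\cV$, block fields $f_n$ as in Lemma \ref{approx}, and a free ultrafilter $\mathcal{U}$ on $\mathbb{N}$. For a test function $\beta$ we write
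\[
h=R(\beta)f,\qquad h_n=R(\beta)f_n .
\]
By part 1) of Lemma \ref{approx}, $\|h_n\|\to\|h\|$.

We first pass to the limit in the increments. The group $P$ acts unitarily on $L^2(\Omega\times P)$ by
\[
\sigma(p)u(\omega,x)=\delta(p)^{-1/2}u(\omega,xp).
\]
Hence it acts on the Hilbert space ultrapower along $\mathcal{U}$. Let $\cH$ be the closed subspace of the ultrapower on which this action, still denoted by $\sigma$, is continuous.

For a Borel function $\Phi\ge0$ on $G$ we have
\begin{equation}\label{trace}
\int_P\int_G\Phi(pg)|\beta(g)|\,dg\,dp\le C\|\beta\|_\infty\int_G\Phi ,
\end{equation}
where $C$ depends only on a compact set containing the support of $\beta$. This is because $x\mapsto\int_P|\beta(p^{-1}x)|\,dp$ is left $P$-invariant and is bounded by $C\|\beta\|_\infty$ on $K$. Let $u_n(g)$ be the restriction of $R_gJh_n=R_gR(\beta)Jf_n$ to $\Omega\times P$. By (\ref{trace}) and the Cauchy--Schwarz inequality, the maps $u_n:G\to L^2(\Omega\times P)$ are uniformly bounded and equicontinuous on compact sets. Let $\Theta h(g)$ be the class of the sequence $(u_n(g))$ in the ultrapower.

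The map $\Theta h$ is continuous and satisfies $\Theta h(pg)=\delta(p)^{1/2}\sigma(p)\Theta h(g)$, so it takes values in $\cH$. By equicontinuity and Lemma \ref{iso},
\[
\int_K\|\Theta h(k)\|^2dk=\lim_{\mathcal{U}}\|Jh_n\|^2=\|h\|^2 .
\]
So $\Theta h$ depends only on $h$, and $\Theta$ extends to an isometric intertwiner from the subrepresentation generated by $f$ into $\Ind_P^G\sigma$.

Next we pass to the limit in the observables. Let $\mathcal{A}$ be the algebra of uniformly bounded sequences $F=(F_n)$ of Borel functions on $\widehat{\Omega}$ such that
\[
\sup_n\,\sup_{z}|F_n(zg)-F_n(z)|\to0\quad\text{as }g\to e .
\]
With the supremum norm, this is a commutative C*-algebra on which $G$ acts continuously. It has the invariant state $\zeta(F)=\lim_{\mathcal{U}}\int F_n$. It acts on $\cH$ through multiplication by the restrictions of the $F_n$ to $\Omega\times P$, and $\sigma(p)F\sigma(p)^{-1}=R_pF$.

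\begin{lemma}\label{uniform}
For all $F\in\mathcal{A}$ and $g\in G$ we have
\[
\langle F\,\Theta h(g),\Theta h(g)\rangle=\zeta(F)\,\|\Theta h(g)\|^2 .
\]
\end{lemma}

\noindent\textbf{Proof.} The given element of $\mathcal{A}$ lies in a separable $G$-invariant unital C*-subalgebra. Write this subalgebra as $C(W)$. Then $G$ acts continuously on $W$, preserving $\zeta$, and $\cH$ is a covariant representation. Applying (\ref{decay}) to each term of a sequence shows that $W$ mixes summably. Let $W_0$ be given by Lemma \ref{generic}.

We claim that for $u=\Theta h(g)$, the measure $\nu_u$ is concentrated on $W_0$. After translating $\beta$ we may assume $g=e$. Let $\beta_1\in C_c(G)$ be a probability density. Choose $\beta_2\in C_c(G)$ with $\beta_2(y)\ge\beta_1(xy)$ for all $x\in\operatorname{supp}\beta$ and $y\in G$. For $F\in C(W)$ with $0\le F\le1$ we then have
\[
R(\beta_1)F_n(\omega,p)\le R(\beta_2)F_n(\omega,px)\qquad(x\in\operatorname{supp}\beta).
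\]
Also $|Jh_n(\omega,p)|^2\le\|\beta\|_1\int|Jf_n(\omega,px)|^2|\beta(x)|\,dx$. Using (\ref{trace}) and (\ref{unfold}) we get
\[
\nu_u(R(\beta_1)F)\le C'\lim_{\mathcal{U}}\int_{\widehat{\Omega}}R(\beta_2)F_n\cdot Q(Jf_n),
\]
with $C'$ independent of $F$. By the uniform integrability in Lemma \ref{iso}, for every $\varepsilon>0$ there is $C_\varepsilon$, independent of $F$, such that the right hand side is at most $C_\varepsilon\zeta(F)+\varepsilon$. So the measure $F\mapsto\nu_u(R(\beta_1)F)$ is absolutely continuous with respect to $\zeta$. It agrees with $\nu_u$ on the invariant nullset $W\setminus W_0$, which proves the claim.

Thus $\Theta$ maps into the representation induced from the $P$-invariant subspace $\cH'=1_{W_0}\cH$. Let $\cH_s\subseteq\cH'$ consist of the $N$-fixed vectors whose spectral measure for $\sigma(a)$ is singular. This closed subspace is $P$-invariant, because $a$ is central in $P/N$. The representation of $P$ on $\cH'\ominus\cH_s$ is dispersive, so by the assumption on $\cV$ the corresponding component of $\Theta$ is zero. As $\Theta h$ is continuous, $\Theta h(g)\in\cH_s$ for every $g$. Now apply Lemma \ref{rigid}. $\square$

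\begin{lemma}\label{variation}
Let $\chi$ be a real continuous function on $P\backslash G$ and let
\[
c(\chi)=\int_K\chi(k)^2\|\Theta h(k)\|^2dk .
\]
Then $\lim_{\mathcal{U}}\|Q(\chi Jh_n)-c(\chi)\|_1=0$.
\end{lemma}

\noindent\textbf{Proof.} Put $Q_n=Q(\chi Jh_n)$ and $c=c(\chi)$. For $F\in\mathcal{A}$, by (\ref{unfold}), equicontinuity in $k$ and Lemma \ref{uniform},
\begin{equation}\label{weak}
\lim_{\mathcal{U}}\int_{\widehat{\Omega}}F_nQ_n=\int_K\chi(k)^2\langle(R_kF)\,\Theta h(k),\Theta h(k)\rangle\,dk=c\,\zeta(F).
\end{equation}

As $g\to e$, we have $R_g\chi\to\chi$ uniformly, and $\|R_gJh_n-Jh_n\|\to0$ uniformly in $n$. By (\ref{lip}), $\|R_gQ_n-Q_n\|_1\to0$ uniformly in $n$. So for $\varepsilon>0$ there is a symmetric probability density $\theta\in C_c(G)$ with $\|R(\theta)Q_n-Q_n\|_1<\varepsilon$ for all $n$. The sequence
\[
F_n=R(\theta)\operatorname{sgn}\big(R(\theta)Q_n-c\big)
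\]
belongs to $\mathcal{A}$, and $\|R(\theta)Q_n-c\|_1=\int F_n(Q_n-c)$. By (\ref{weak}) this tends to $0$ along $\mathcal{U}$. Hence $\lim_{\mathcal{U}}\|Q_n-c\|_1\le\varepsilon$. $\square$\bigskip

\noindent\textbf{Proof of Theorem \ref{crit}.} We use the martingale central limit theorem in the following form \cite[Theorem 3.2]{hh}. Let $(Z_{n,j})_j$ be finite martingale difference sequences such that $\E\max_jZ_{n,j}^2\to0$ and $\sum_jZ_{n,j}^2$ tends to a constant $c$ in probability. Then $\sum_jZ_{n,j}$ tends to $\mathcal{N}(0,c)$ in law.

Let $\beta$ be real. Lemma \ref{variation} with $\chi=1$ says that
\begin{equation}\label{qv}
\sum_v(d_vh_n)^2\to\|h\|^2\quad\text{in }L^1(\widehat{\Omega})\text{ along }\mathcal{U}.
\end{equation}
The $K$-invariant measure on the compact space $P\backslash G$ has no atoms, and $\|\Theta h\|$ is bounded on $K$. So for $\varepsilon>0$ there are continuous functions $\chi_1,\ldots,\chi_r$ with $c(\chi_i)<\varepsilon$, such that at each point of $P\backslash G$ one of them equals $1$. By (\ref{equiv}),
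\[
\max_v(d_vh_n)^2\le\max_iQ(\chi_iJh_n)\le\varepsilon+\sum_{i=1}^r\big|Q(\chi_iJh_n)-c(\chi_i)\big| .
\]
Using Lemma \ref{variation} again, we get
\begin{equation}\label{jumps}
\max_v(d_vh_n)^2\to0\quad\text{in }L^1(\widehat{\Omega})\text{ along }\mathcal{U}.
\end{equation}

Choose a subsequence along which the $L^1$ errors in (\ref{qv}) and (\ref{jumps}) are summable. Along it, for almost every $g$, both limits hold in $L^1(\Omega)$ at the point $g$. For such $g$, the variables $h_n(\cdot,g)=\sum_vd_vh_n(\cdot,g)$ tend in law to $\mathcal{N}(0,\|h\|^2)$. By part 3) of Lemma \ref{approx}, this is the law of $h(\cdot,g)$.

Finally, let $\beta$ run through an approximate identity. Then $h\to f$ in $L^2(\widehat{Y})$, so along a subsequence $h(\cdot,g)\to f(\cdot,g)$ in $L^2(Y)$ for almost every $g$. Hence $f(\cdot,g)$ has law $\mathcal{N}(0,\|f\|^2)$ for almost every $g$. $\square$

\section{Eigenfunctions and singular spectrum}\label{reps}

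It remains to see which representations satisfy the assumption of Theorem \ref{crit}. In the real case, the next lemma rests on a virial identity of Rellich type.

\begin{lemma}\label{spherical}
Let $\pi$ be an irreducible tempered subrepresentation of $\Ind_P^G\sigma$ with a $K$-fixed vector $\phi\ne0$. Then $\sigma(a)$ has an $N$-fixed eigenvector. In particular, $\sigma$ is not dispersive.
\end{lemma}

\noindent\textbf{Proof.} We have $\phi(pk)=\delta(p)^{1/2}\sigma(p)u$, where $u=\phi(e)\neq0$.

\emph{The real case.} The $K$-fixed vectors of $\pi$ form a line. So $\phi$ is a smooth vector valued function on $X$ and a joint eigenfunction of the invariant differential operators. In particular, $u$ is a smooth vector.

The group $S=NA$ acts simply transitively on $X$, so the metric of $X$ is a left invariant metric on $S$. Choose an orthonormal basis $E_j$ of the Lie algebra of $S$, consisting of a basis of the Lie algebra $\mathfrak{a}$ of $A$ and of root vectors. Let $\alpha_j$ be the root of $E_j$, with $\alpha_j=0$ for $E_j\in\mathfrak{a}$. Put $c_j=\frac12d\delta(E_j)$. The left invariant vector field $E_j$ has formal adjoint $-E_j+2c_j$, so the Laplacian is
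\[
\Delta=\sum_j(E_j-c_j)^2-\sum_jc_j^2 .
\]
Write $E_ju$ for $d\sigma(E_j)u$. Applying $E_j-c_j$ to the function $\delta(s)^{1/2}\sigma(s)u$ amounts to replacing $u$ by $E_ju$. Hence $u$ is an eigenvector of the symmetric operator $L=\sum_jE_j^2$. For $H$ in the open positive chamber of $\mathfrak{a}$ we get
\[
0=\langle[H,L]u,u\rangle=\sum_j2\alpha_j(H)\langle E_j^2u,u\rangle=-2\sum_j\alpha_j(H)\|E_ju\|^2 .
\]
So every root vector kills $u$, and $u$ is fixed by $N$.

The functions $\langle\phi(\cdot),y\rangle$, for $y$ in the space of $\sigma$, are now $N$-invariant joint eigenfunctions on $X$ with the same eigenvalues. Such functions form a finite dimensional space. Indeed, by Harish-Chandra's isomorphism, the invariant differential operators act on $N$-invariant functions, after a shift by $\delta^{1/2}$, as the Weyl group invariant operators with constant coefficients on $A$ \cite[Chapters II and III]{helgason}. It follows that $\sigma(P)u$ spans a finite dimensional space of $N$-fixed vectors. This space contains an eigenvector of $\sigma(a)$.

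\emph{The $p$-adic case.} Being spherical and tempered, $\pi$ is contained in the principal series induced from a unitary unramified character \cite{macdonald}. Let $I$ be the standard Iwahori subgroup, let $N_0=N\cap I$, and let $e_0$ denote averaging over $N_0$. The operator $T=\delta(a)^{-1/2}e_0\pi(a)$ preserves the finite dimensional space $\pi^I$. The projection to the Jacquet module is injective on $\pi^I$ and turns $T$ into the normalized action of $a$ \cite[Section 2]{casselman}. So the eigenvalues of $T$ on $\pi^I$ are values at $a$ of Weyl conjugates of the inducing character, and they have modulus $1$.

Evaluation at $e$ is a nonzero map on $\pi^I$, and it intertwines $T$ with $e_0\sigma(a)$. Hence there is an $N_0$-fixed vector $u'\neq0$ with $e_0\sigma(a)u'=cu'$ and $|c|=1$. Since $e_0$ is an orthogonal projection, $\sigma(a)u'=cu'$. Then $u'$ is fixed by all the groups $a^{-m}N_0a^m$, whose union is $N$. $\square$

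\begin{lemma}\label{rankone}
Let $G$ be a Lie group of real rank one and let $\sigma$ be dispersive. Then $\Ind_P^G\sigma$ is contained in a multiple of $L^2(G)$.
\end{lemma}

\noindent\textbf{Proof.} We recall the structure of $N$. Its Lie algebra is $\mathfrak{g}_\alpha\oplus\mathfrak{g}_{2\alpha}$, with summands of dimensions $m_1>0$ and $m_2\ge0$. Let $Z=\exp\mathfrak{g}_{2\alpha}$. The group $N$ is abelian or of Heisenberg type. So its irreducible representations are the characters of $N/Z$, indexed by $\mathfrak{g}_\alpha^*$, and one representation for each nontrivial character of $Z$, indexed by $\mathfrak{g}_{2\alpha}^*\setminus\{0\}$. When $m_2>0$, the Plancherel measure of $N$ is equivalent to the Lebesgue measure on $\mathfrak{g}_{2\alpha}^*$. The group $A$ dilates the two root spaces, and $M\cap K$ is transitive on the unit sphere of each root space of dimension greater than $1$. Hence $M$ has finitely many orbits on the dual of $N$, and the orbit of a nontrivial representation is open in $\mathfrak{g}_\alpha^*$ or in $\mathfrak{g}_{2\alpha}^*$.

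We may assume that $\sigma$ is separable. Let $S=NA$. Since $P/S$ is a compact group, $\Ind_P^G\sigma$ is contained in $\Ind_S^G(\sigma|_S)$. We claim that $\sigma|_S$ is contained in a representation induced from $N$.

On the $N$-fixed vectors, $\sigma(a)$ has absolutely continuous spectrum, and hence so has the flow $A\cong\mathbb{R}$. This part is therefore contained in a multiple of $L^2(A)=\Ind_N^S1$. On its orthogonal complement, the spectral measure of $N$ lives on the nontrivial irreducible representations. Send such a representation to $\log|\xi|$ if its parameter is $\xi\in\mathfrak{g}_\alpha^*$, and to $\frac12\log|\xi|$ if its parameter is $\xi\in\mathfrak{g}_{2\alpha}^*$. This map turns the action of $A$ into translation, so it gives a system of imprimitivity based on $S/N$. By Mackey's imprimitivity theorem \cite[Chapter 6]{folland}, this part is induced from $N$. The claim follows.

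Induction commutes with direct integrals, and $\Ind_N^G\eta$ depends only on the $M$-orbit of $\eta$. So it suffices to show that $\Ind_N^G\eta$ is contained in a multiple of $L^2(G)$ for each irreducible $\eta$. There are three cases.

If $\eta$ is trivial, then $\Ind_N^G\eta$ is a sum of direct integrals of unitary principal series with respect to Lebesgue measure. By Harish-Chandra's Plancherel theorem, each principal series occurs in $L^2(G)$ with a density that is positive almost everywhere \cite[Chapter XIII]{knapp}. This settles the first case.

If $\eta$ is nontrivial on $Z$, its orbit has positive Plancherel measure. So $\Ind_N^G\eta$ is contained in $\Ind_N^GL^2(N)=L^2(G)$.

If $\eta$ is a nontrivial character of $N/Z$, then in the same way $\Ind_N^G\eta$ is contained in $\Ind_N^GL^2(N/Z)=L^2(Z\backslash G)$. We may assume $m_2>0$. We use the argument for strongly tempered subgroups from \cite[Section 6.2]{sv}. Normalize the metric so that $\alpha$ has length $1$. Harish-Chandra's estimate \cite[Chapter VII]{knapp} reads
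\[
\Xi(g)\le C(1+t)^Ce^{-(m_1/2+m_2)t},\qquad t=\operatorname{dist}(K,gK).
\]
For $g=\exp V$ with $V\in\mathfrak{g}_{2\alpha}$ large, we have $t=\log|V|+O(1)$. Since $m_1>0$, the function $\Xi$ is integrable on $Z$.

Let $\lambda$ be the left regular representation. For $w\in C_c(G)$ put $w^\flat(g)=\int_Zw(zg)\,dz$. For a test function $\beta$,
\[
\|(\lambda(\beta)w)^\flat\|^2_{L^2(Z\backslash G)}=\int_Z\langle\lambda(\beta)^*\lambda(z)\lambda(\beta)w,w\rangle\,dz\le C_\beta\|w\|^2\int_Z\Xi(z)\,dz ,
\]
where the operator norm is bounded as in the proof of (\ref{decay}). So $w\mapsto(\lambda(\beta)w)^\flat$ extends to a bounded intertwiner from $L^2(G)$ to $L^2(Z\backslash G)$. As $\beta$ varies, the ranges of these maps span a dense subspace. Hence $L^2(Z\backslash G)$ is contained in a multiple of $L^2(G)$. $\square$\bigskip

\noindent\textbf{Proof of Theorem \ref{singular}.} Both subspaces are closed under complex conjugation. Let $\sigma$ be dispersive. We saw in Section \ref{martingale} that $L^2_*(Y)$ is tempered. So by Lemma \ref{spherical}, every intertwiner from the subspace in 1) into $\Ind_P^G\sigma$ vanishes on each of the irreducible representations that span it. By Lemma \ref{rankone}, the subspace in 2) has no nonzero intertwiner into $\Ind_P^G\sigma$ either. In both cases Theorem \ref{crit} applies. $\square$\bigskip

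\noindent\textbf{Proof of Theorem \ref{waves}.} Let $Y$ be the space of continuous functions on $X$, endowed with the law of $f$, and regard $f$ as the function $(y,g)\mapsto y(gK)$ in $L^2(\widehat{Y})$. There is a test function $\beta$, depending only on $\varphi$, with $f=R(\beta)f$. So $\E f$ is defined everywhere and is a continuous eigenfunction. Thus $f_0=f-\E f$ is a random eigenfunction and a nonzero $K$-fixed vector in $L^2_*(Y)$. The eigenfunction equation gives
\[
\langle R_gf_0,f_0\rangle=\varphi(g)\|f_0\|^2 .
\]
Hence $\varphi$ is a positive definite spherical function, and $f_0$ generates an irreducible representation.

Assume that $f$ is local. Then $L^2_*(Y)$ is tempered, and so is $\varphi$. Let $g_1,\ldots,g_r\in G$ and $t_1,\ldots,t_r\in\mathbb{R}$. Apply part 1) of Theorem \ref{singular} to $\sum_it_iR_{g_i}f_0$. We get that for almost every $g$, the variable $\sum_it_if_0(\cdot,gg_i)$ is a centered Gaussian with variance
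\[
\|f_0\|^2\sum_{i,j}t_it_j\varphi(g_i^{-1}g_j).
\]
By continuity of the sample functions, this also holds for $g=e$. So $f_0/\|f_0\|$ is the Gaussian wave of $\varphi$.

Conversely, assume that $\varphi$ is tempered and that $f_0$ is a multiple of its Gaussian wave. Then $\varphi$ is a pointwise limit of finite sums $\sum_i\langle\lambda(g)w_i,w_i\rangle$ with real $w_i\in L^2(G)$. Let $B_i$ be independent white noises on $G$. Their restrictions to the sets $\gamma D$ are independent, so together they form a Bernoulli action of $\Gamma$. The Gaussian fields
\[
g\longmapsto\sum_i\int_Gw_i(g^{-1}x)\,dB_i(x)
\]
are factors of this action, and their finite dimensional distributions converge to those of the wave. Every finite valued function on $Y$ can be approximated in measure by finite valued functions of finitely many values of $f_0$ that are continuous almost everywhere. Hence its process is a weak* limit of factors of i.i.d., and $f$ is local. $\square$

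\end{document}
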